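\documentclass[a4paper, 12pt]{article}

\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\noi}{\noindent}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\TT}{\mathcal T}
\newcommand{\afr}{\mathfrak a}
\newcommand{\Ms}{M^{\rm sph}}

\title{On the Hardy-Littlewood maximal inequality for groups and buildings of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a criterion for the Hardy-Littlewood maximal operator of a graph of exponential growth to be of weak type $(1,1)$. The criterion is satisfied by every finitely generated acylindrically hyperbolic group, with every finite generating set, and it passes to direct products. As an application, we prove the weak type $(1,1)$ inequality for all Coxeter groups and right-angled Artin groups with their standard generators, for the braid groups with their Garside generators, and for all thick regular locally finite buildings.
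\end{abstract}

\tableofcontents

\bigskip

\section{Introduction}

The subject of this paper\footnote{AMS Classification: 42B25, 43A15, 20F65, 20F55, 20E42. \\ Keywords: maximal operators, acylindrically hyperbolic groups, Coxeter groups, buildings, Poincar\'e series.} is the behaviour on $\ell^1$ of the Hardy-Littlewood maximal operator in spaces whose balls grow exponentially. It belongs to a line of work running from Str\"omberg's theorem on symmetric spaces \cite{St} to the recent paper of Fujiwara and Nevo \cite{FN} on discrete groups. Our tools are the Poincar\'e series of the space, taken at its critical point, and a count of branch points in trees.

We mostly consider graphs $X$ of two kinds: Cayley graphs of finitely generated groups, and chamber graphs of buildings. They carry the graph metric $d$ and the counting measure. The maximal operators attached to the balls $B(x,n)$ and to the spheres $S(x,n)$ are
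$$
Mf(x)=\sup_{n\geqslant 0}\frac{1}{|B(x,n)|}\sum_{y\in B(x,n)}|f(y)|\ ,\quad
\Ms f(x)=\sup_{n\geqslant 0}\frac{1}{|S(x,n)|}\sum_{y\in S(x,n)}|f(y)|\ .
$$
An operator $T$ is of {\it weak type $(1,1)$} if $|\{ |Tf|>\lambda\}|\leqslant C\Vert f\Vert_1/\lambda$ for all $f\in \ell^1(X)$ and $\lambda>0$. When the growth is exponential the measure is not doubling, so Vitali's covering argument does not apply to $M$.
\smallskip

We begin with the following result.

\begin{theorem} (Theorem \ref{AH}) Let $G$ be a finitely generated acylindrically hyperbolic group. For every finite generating set of $G$, the operators $M$ and $\Ms$ are of weak type $(1,1)$.
\end{theorem}

\noi This covers the mapping class groups of closed surfaces of positive genus, the groups ${\rm Out}(F_n)$, $n\geqslant 2$, and the non-elementary relatively hyperbolic groups (cf. \cite{Os}). The proof makes no assumption on the geodesics of the word metric, and for this reason it also applies to Riemannian metrics.

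\begin{theorem} (Theorem \ref{Manifold}) On the universal cover of a closed connected Riemannian manifold with acylindrically hyperbolic fundamental group, the centred Hardy-Littlewood maximal operator is of weak type $(1,1)$.
\end{theorem}

In these two theorems the balls have volume comparable to $\omega^n$, where $\omega$ is the growth rate. In a direct product, or in an affine building, the volume may instead be of order $n^{r-1}\omega^n$ with $r\geqslant 2$. To treat all cases together we introduce in {\S}3 the notion of a {\it branching system of type $(\omega ,r)$}.

\begin{theorem} (Theorem \ref{Criterion}) Suppose that $X$ has a branching system of type $(\omega ,r)$, and that summation over the spheres of radius $n$ has norm $O(\theta^n)$ on $\ell^2(X)$ for some $\theta<\omega$. Then the operator with kernel $(1+d(x,y))^{1-r}\,\omega^{-d(x,y)}$ is of weak type $(1,1)$.
\end{theorem}

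From this criterion we deduce our main application.

\begin{theorem} (Theorem \ref{Main}) The operator $M$ is of weak type $(1,1)$ on:

(a) every Coxeter group of finite rank, with its Coxeter generators;

(b) every finitely generated right-angled Artin group, with its standard generators;

(c) every braid group, with the simple braids as generators;

(d) the chamber graph of every thick regular locally finite building of finite rank.

\noi In cases (a), (b) and (d) the same is true of $\Ms$ whenever the growth is exponential.
\end{theorem}

\noi For homogeneous trees and free groups the weak type $(1,1)$ inequality goes back to Rochberg and Taibleson \cite{RT}; see Cowling, Meda and Setti \cite{CMS} and Naor and Tao \cite{NT}. Fujiwara and Nevo \cite{FN} extended it to non-elementary hyperbolic groups. For Coxeter groups, right-angled Artin groups and braid groups, with suitable word metrics, they proved a weak type inequality in $L(\log L)^c$, leaving the endpoint $L^1$ open. As far as we know these were the best results for word metrics. Parts (a), (b) and (c) settle the endpoint for the three families.
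\medskip

Several of our ideas have a known origin. Dominating $M$ by a single kernel, and slicing transversally to the direction of growth in higher rank, are due to Str\"omberg \cite{St}. Comparing the size of $f$ with the radius of the ball is a device of \cite{NT}. The measures of {\S}3 are Patterson's \cite{Pa}. Our use of branch points is close in spirit to the half-space lemmas used for percolation by Hutchcroft \cite{Hu} and by Choi and Seo \cite{CS}, and to the separators of Fujiwara and Sela \cite{FS}.
\medskip

For direct products we only treat unions of generating sets of the factors, and for braid groups only the Garside generators. For other generating sets we lack the lower bound on the volume which would compensate for the factor $(1+d)^{1-r}$.
\medskip

\noi {\bf Remark 1.} Applied to a Dirac mass, Theorem \ref{AH} gives $|B(x,n)|\leqslant C\omega^n$ in any acylindrically hyperbolic group. We claim no priority for this by-product; see \cite{Co} for hyperbolic groups and \cite{Ya} for Cayley graphs with a contracting element.
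\medskip

\noi {\bf Remark 2.} Our inequalities concern the action of a group on itself. They do not extend to all measure preserving actions, as Tao's example for the free group shows \cite{Ta}.
\medskip

Here is the plan of the paper. Notation is fixed in {\S}2. In {\S}3 we define branching systems and treat the case $r=1$. Such systems are constructed for acylindrically hyperbolic groups in {\S}4 and for buildings in {\S}5. The general criterion and its application are proved in {\S}6.

\section{Notation}

The letters $c$ and $C$ stand for positive constants which depend only on the space under study and may change from line to line. We set $\NN =\{0,1,2,...\}$.
\smallskip

A countable metric space $(X,d)$ is called {\it homogeneous} if the closed balls $B(x,n)$, $n\geqslant 0$ real, have a finite cardinal which is independent of $x$ and at most exponential in $n$. Its {\it growth rate} and its {\it Poincar\'e series} are
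$$
\omega_X=\limsup_{n\to\infty} |B(x,n)|^{1/n}\ ,\qquad P_X(t)=\sum_{y\in X}t^{d(x,y)}\ .
$$
The series converges for $0<t<1/\omega_X$. We say that $X$ is {\it divergent} if $P_X(1/\omega_X)=\infty$.
\smallskip

Graphs are connected and are identified with their vertex sets. If $X$ is a homogeneous graph, we put $\sigma_n=|S(x,n)|$ and $A_nf(x)=\sum_{y\in S(x,n)}f(y)$. Operator norms are taken on $\ell^2(X)$. Since $\sigma_{n+m}\leqslant \sigma_n\sigma_m$, Fekete's lemma gives, for $X$ infinite,
\begin{equation}\label{Fekete}
\sigma_n\geqslant \omega_X^n\ ,\ n\geqslant 0\ .
\end{equation}
Thus an infinite homogeneous graph is divergent. A product of graphs is always given the sum of the metrics of its factors.
\smallskip

For $\omega>1$ and an integer $r\geqslant 1$ we set
$$
K_{\omega ,r}f(x)=\sum_{y\in X}(1+d(x,y))^{1-r}\,\omega^{-d(x,y)}f(y)\ .
$$
On an infinite homogeneous graph we have $Mf\leqslant \Ms f$, and
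\begin{align}
\Ms f\leqslant C\,K_{\omega ,r}|f| &\quad {\rm if}\ \sigma_n\geqslant c\,(1+n)^{r-1}\omega^n\ \text{for all } n, \label{DomSphere}\\
Mf\leqslant C\,K_{\omega ,r}|f| &\quad {\rm if}\ |B(x,n)|\geqslant c\,(1+n)^{r-1}\omega^n\ \text{for all } n. \label{DomBall}
\end{align}
By monotone convergence, the weak type of $K_{\omega ,r}$ need only be checked on non-negative functions of finite support.
\smallskip

By a {\it measure} on a set $\Omega$ we mean a finite, non-negative, finitely additive function defined on all the subsets of $\Omega$.
\smallskip

The Gromov product is $(y|z)_x=\frac12 (d(x,y)+d(x,z)-d(y,z))$. If $v$ is a vertex of a rooted tree $\TT$, its {\it depth} is its distance to the root, and $\TT_v$ is the set of its descendants, $v$ included. Trees need not be locally finite.
\smallskip

Let $(W,S)$ be a Coxeter system with $S$ finite and length function $l$. Let $X$ be the chamber graph of a building of type $(W,S)$, with Weyl distance $\delta$, so that $d=l\circ\delta$ (cf. \cite{AB}). The building is {\it thick, regular and locally finite} if, for each $s\in S$, all $s$-panels have the same cardinal $q_s+1$, with $2\leqslant q_s<\infty$. For a reduced expression $w=s_1\cdots s_n$ we set $q_w=q_{s_1}\cdots q_{s_n}$. We use the following standard facts.
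\smallskip

(i) For each $x$ there are $q_w$ chambers $y$ with $\delta (x,y)=w$. Hence $X$ is homogeneous and $P_X(t)=\sum_{w}q_wt^{l(w)}$.

(ii) If $l(ww')=l(w)+l(w')$, then $\delta (x,z)=ww'$ if and only if there is a chamber $y$ with $\delta (x,y)=w$ and $\delta (y,z)=w'$, and this $y$ is unique. Hence the Hecke operators $T_wf(x)=\sum_{\delta (x,y)=w}f(y)$ satisfy $T_{ww'}=T_wT_{w'}$.

(iii) Fix a chamber $o$. The map $\rho =\delta (o,\cdot )$ : $X\lra W$ is $1$-Lipschitz, and it maps every apartment containing $o$ isometrically onto $W$.

(iv) The graph $X$ is the product of the chamber graphs of buildings attached to the irreducible factors of $(W,S)$.

\section{Poincar\'e series and branching systems}

We start from a finitely additive form of Patterson's construction.

\begin{lemma}\label{Density} Let $X$ be a divergent homogeneous space with growth rate $\omega>1$. Fix a sequence $t_k$ increasing strictly to $1/\omega$ and a non-principal ultrafilter on $\NN$. Then the limits along this ultrafilter
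$$
\nu_x(B)=\lim_k\ \frac{1}{P_X(t_k)}\sum_{z\in B}t_k^{d(x,z)}\ ,\ x\in X,\ B\subset X\ ,
$$
define measures of mass $1$ which vanish on finite sets and satisfy $\nu_y\geqslant \omega^{-d(x,y)}\nu_x$. Moreover $\nu_{gx}(gB)=\nu_x(B)$ for every isometry $g$ of $X$.
\end{lemma}

\noi {\it Proof}. We have $P_X(t_k)\to\infty$ by divergence, and $t_k^{d(y,z)}\geqslant t_k^{d(x,y)}t_k^{d(x,z)}$ because $t_k<1$. All the assertions follow.
\medskip

Let $X$ be a homogeneous space, $\omega>1$ and $r\geqslant 1$ an integer. A {\it branching system of type $(\omega ,r)$} on $X$ consists of a set $\Omega$ and, for each $x\in X$, of a measure $\nu_x$ of mass $1$ on $\Omega$, a {\it colour} $\chi (x)$ in some set, a {\it height} $h(x)\in\ZZ$, a subset $U(x)\subset\Omega$, and two disjoint subsets $U_0(x)$, $U_1(x)$ of $U(x)$. We require that for some constant $A$:
\smallskip

(B1) $\nu_y\geqslant\omega^{-d(x,y)}\nu_x$ for all $x$, $y$.

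(B2) $\nu_x(U_i(x))\geqslant 1/A$ for all $x$ and $i=0,1$.

(B3) If $\chi (x)=\chi (y)$ and $h(x)<h(y)$, then for each $i$ the set $U(y)$ is either contained in $U_i(x)$ or disjoint from it.

(B4) Among the points of a given colour and a given height, the sets $U(x)$ are equal or disjoint, and each of them comes from at most $A$ points.

(B5) At most $A(1+n)^{r-1}$ colours occur in a ball of radius $n$. If $\chi (x)=\chi (y)$, then $|h(x)-h(y)|\leqslant A\,d(x,y)$.
\medskip

Conditions (B1) and (B2) will be used through the inequality
\begin{equation}\label{Kernel}
\omega^{-d(x,y)}\leqslant A\,\nu_y(U_i(x))\ ,\ x,y\in X,\ i=0,1\ .
\end{equation}
Conditions (B3) and (B4) will be used through the next lemma.

\begin{lemma}\label{Count} Let $\mu$ be a measure on $\Omega$ and $\lambda>0$. The number of points $x$ of a given colour such that $\mu (U_0(x))\geqslant\lambda$ and $\mu (U_1(x))\geqslant\lambda$ is at most $A\,\mu (\Omega )/\lambda$.
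\end{lemma}

\noi {\it Proof}. Let $x_1,...,x_N$ be such points, listed by non-decreasing height, for which the pairs $(h(x_j),U(x_j))$ are distinct. By (B4) it suffices to show that $N\lambda\leqslant\mu (\Omega )$.

We construct by induction on $j$ a family ${\mathcal D}_j$ of at least $j$ pairwise disjoint sets, each of the form $U_i(x_k)$ with $k\leqslant j$. Let ${\mathcal D}_0$ be empty. Suppose that $U(x_j)$ meets a member $U_i(x_k)$ of ${\mathcal D}_{j-1}$. Then $h(x_k)<h(x_j)$ by (B4), so $U(x_j)\subset U_i(x_k)$ by (B3). Thus $U(x_j)$ meets at most one member of ${\mathcal D}_{j-1}$. We get ${\mathcal D}_j$ by removing this member, if it exists, and adding the two non-empty sets $U_0(x_j)$ and $U_1(x_j)$. Every member of ${\mathcal D}_N$ has measure at least $\lambda$, whence the result.

\begin{theorem}\label{RankOne} If $X$ has a branching system of type $(\omega ,1)$, then $K_{\omega ,1}$ is of weak type $(1,1)$.
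\end{theorem}

\noi {\it Proof}. Let $f\geqslant 0$ have finite support. The measure $\mu =\sum_yf(y)\nu_y$ has mass $\Vert f\Vert_1$, and by (\ref{Kernel}) we have $K_{\omega ,1}f(x)\leqslant A\,\mu (U_i(x))$ for $i=0,1$. By (B5) there are at most $A$ colours. Lemma \ref{Count} then gives $|\{K_{\omega ,1}f>\lambda\}|\leqslant A^3\Vert f\Vert_1/\lambda$.
\medskip

When $r\geqslant 2$ we shall also need, for a graph $X$, the spectral condition
\begin{equation}\label{Gap}
\Vert A_n\Vert\leqslant C\theta^n\ \text{for all } n,\ \text{with } 1\leqslant\theta<\omega\ .
\end{equation}
For $r=1$ it is automatic.

\begin{proposition}\label{AutoGap} A homogeneous graph on which $K=K_{\omega ,1}$ is of weak type $(1,1)$ satisfies (\ref{Gap}).
\end{proposition}

\noi {\it Proof}. Let $C_0$ be the weak type constant. For finite sets $E$, $F$ put $Q(E,F)=\langle K1_F,1_E\rangle =Q(F,E)$. If they are non-empty, the set $E'$ of those $x\in E$ with $K1_F(x)>2C_0|F|/|E|$ satisfies
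$$
|E'|\leqslant |E|/2\ ,\qquad Q(E,F)\leqslant 2C_0|F|+Q(E',F)\ .
$$
Fix $0<a<1$ and a finite set $X_0\subset X$. Let $\gamma$ be the least constant such that $Q(E,F)\leqslant\gamma |E|^a|F|^{1-a}$ for all $E,F\subset X_0$. We apply the above to halve the larger of the two sets. Since $\min (|E|,|F|)\leqslant |E|^a|F|^{1-a}$, we get $\gamma\leqslant 2C_0+2^{-\min (a,1-a)}\gamma$. So $\gamma$ is bounded independently of $X_0$. In other words $K$ is of restricted weak type $(p,p)$ for all $1<p<\infty$. By the Marcinkiewicz theorem (\cite{SW}, Chap. V) it is bounded on $\ell^2(X)$.

Let $d(x,y)=n$. There are $\binom{n+k}{k}$ ordered sequences of $k$ vertices, repetitions allowed, along a geodesic from $x$ to $y$. Hence the kernel of $K^{k+1}$ at $(x,y)$ is at least $\binom{n+k}{k}\omega^{-n}$. For $u=1/(2\Vert K\Vert )$, the kernel of the bounded operator $\sum_k u^kK^{k+1}$ at $(x,y)$ is therefore at least $(1-u)^{-n-1}\omega^{-n}$. All kernels being non-negative, we obtain $\Vert A_n\Vert\leqslant C((1-u)\omega )^n$.
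\medskip

A homogeneous graph is called {\it admissible of type $(\omega ,r)$} if it has growth rate $\omega>1$, has a branching system of type $(\omega ,r)$, satisfies (\ref{Gap}), and satisfies $\sigma_n\geqslant c\,(1+n)^{r-1}\omega^n$.

\begin{lemma}\label{Tree} Let $X$ and $(\nu_x)$ be as in Lemma \ref{Density}. Let $\TT$ be a rooted tree and let $\pi$, $v$ be maps from $X$ to the vertices of $\TT$ such that:

(a) the fibres of $v$ have bounded cardinal, and the depth of $v(x)$ is a Lipschitz function of $x$;

(b) each $v(x)$ has two distinct children $v_0(x)$, $v_1(x)$ with $\nu_x(\pi^{-1}(\TT_{v_i(x)}))\geqslant c$.

\noi Then $X$ has a branching system of type $(\omega ,1)$ with a single colour. If $X$ is a graph, it is admissible of type $(\omega ,1)$.
\end{lemma}

\noi {\it Proof}. Take $\Omega =X$, $U(x)=\pi^{-1}(\TT_{v(x)})$, $U_i(x)=\pi^{-1}(\TT_{v_i(x)})$, and let $h(x)$ be the depth of $v(x)$. If $\TT_a$ meets $\TT_b$ and $b$ is at least as deep as $a$, then $\TT_b\subset\TT_a$, and $a=b$ when the depths are equal. Together with (a) this gives (B3) and (B4). The other conditions are assumed. The last assertion follows from Theorem \ref{RankOne}, Proposition \ref{AutoGap} and (\ref{Fekete}).

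\begin{proposition}\label{Product} If $X'$ and $X''$ are admissible of types $(\omega ,r')$ and $(\omega ,r'')$, then $X'\times X''$ is admissible of type $(\omega ,r'+r'')$.
\end{proposition}

\noi {\it Proof}. Take $\Omega =\Omega'\times\Omega''$. For $x=(x',x'')$, define $\nu_x$ by integrating first against $\nu''_{x''}$ and then against $\nu'_{x'}$, and set
$$
\chi (x)=(\chi'(x'),\,\chi''(x''),\,h'(x')-h''(x''))\ ,\quad h(x)=h'(x')\ ,
$$
$$
U(x)=U'(x')\times U''(x'')\ ,\quad U_i(x)=U'_i(x')\times U''_i(x'')\ .
$$
Conditions (B1) and (B2) are clear. If $\chi (x)=\chi (y)$, the difference $h(y)-h(x)$ is the difference of heights in each of the two factors. So (B3) and (B4) follow from the same conditions in the factors. In a ball of radius $n$, once $\chi'$ and $\chi''$ are fixed, $h'-h''$ takes at most $C(1+n)$ values. Hence at most $C(1+n)^{r'+r''-1}$ colours occur, and (B5) holds.

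Finally $A_n=\sum_jA'_j\otimes A''_{n-j}$ and $\sigma_n=\sum_j\sigma'_j\sigma''_{n-j}$. These identities give (\ref{Gap}), the growth rate, and the lower bound on $\sigma_n$.

\section{Acylindrically hyperbolic groups}

An isometric action of $G$ on a metric space $Y$ is {\it acylindrical} if for every $\epsilon$ there are $L$ and $N$ such that, whenever $d_Y(y,y')\geqslant L$, at most $N$ elements of $G$ move both $y$ and $y'$ by at most $\epsilon$. The group $G$ is {\it acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space \cite{Os}. In this section $G$ is such a group, assumed finitely generated.

We need two known results.

\begin{theorem}\label{Quasitree} (a) (Balasubramanya \cite{Ba}) The group $G$ has a generating set, possibly infinite, whose Cayley graph $Y$ is quasi-isometric to a tree, the action of $G$ on $Y$ being acylindrical and non-elementary.

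(b) (Kerr \cite{Ke}) If a graph $Y$ is quasi-isometric to a tree, there are a simplicial tree $\TT$, a map $\pi$ from the vertices of $Y$ to those of $\TT$, and $\eta\geqslant 1$, such that $|d_\TT (\pi y,\pi y')-d_Y(y,y')|\leqslant\eta$ for all $y$, $y'$.
\end{theorem}

We fix $Y$, $\TT$, $\pi$, $\eta$ as in this theorem, and a root of $\TT$. The vertex set of $Y$ is $G$. The map $\pi$ is not assumed to be equivariant.

\begin{proposition}\label{Branch} There exist subsets $O_1,...,O_4$ of $G$ and a map $v$ : $G\lra\TT$ with the following properties.

(a) For each $i$, two left translates of $O_i$ cover $G$.

(b) For each $x$, there are two distinct children $v_0$, $v_1$ of $v(x)$ and indices $i_0$, $i_1$ such that $\pi (xO_{i_0})\subset\TT_{v_0}$ and $\pi (xO_{i_1})\subset\TT_{v_1}$.

(c) The distances $d_\TT (v(x),\pi (x))$ and the cardinals of the fibres of $v$ are bounded.
\end{proposition}

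\noi {\it Proof}. We write $(y|z)$ for the Gromov product in $Y$ based at $1$, and $|y|=d_Y(1,y)$. The map $\pi$ changes Gromov products by at most $3\eta /2$. In particular
\begin{equation}\label{Hyp}
(y|y'')\geqslant\min\{(y|y'),(y'|y'')\}-3\eta\ .
\end{equation}
Let $L\geqslant 1$ and $N$ be integers given by acylindricity for $\epsilon =7\eta$.

Since the action is non-elementary, high powers $a$, $b$ of two independent loxodromic elements freely generate a subgroup which is quasi-isometrically embedded in $Y$. Such an embedding distorts Gromov products at most affinely. So there is $\kappa\geqslant 1$ such that
$$
n/\kappa -\kappa\leqslant (u|u')\leqslant\kappa n+\kappa
$$
whenever $u$, $u'$ are reduced words in $a$, $b$ whose longest common prefix has length $n$. Choose a positive integer $j$ with $j/\kappa -2\kappa -4\eta\geqslant L$. Put $R=\kappa j+\kappa +5\eta$, and choose a positive integer $k$ with $k/\kappa -2\kappa -6\eta\geqslant R$. We set
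$$
g_1=a^jba^k,\quad g_2=a^jb^{-1}a^k,\quad g_3=a^{-j}ba^k,\quad g_4=a^{-j}b^{-1}a^k,
$$
$$
O_i=\{z\in G\ ;\ (z|g_i)\geqslant R\}\ .
$$
Note that $|g_i|\geqslant R$.
\smallskip

(a) Let $z\in G$. The inverses of $g_i$ and $g_ib$ have no common prefix, so their Gromov product is at most $\kappa$. By (\ref{Hyp}), one of the elements $u\in\{g_i,g_ib\}$ satisfies $(u^{-1}|z)\leqslant\kappa +3\eta$. Both $|u|$ and $(u|g_i)$ are at least $k/\kappa -\kappa$, and $(uz|u)=|u|-(u^{-1}|z)$. By (\ref{Hyp}) again, $(uz|g_i)\geqslant k/\kappa -2\kappa -6\eta\geqslant R$. Thus $z\in u^{-1}O_i$.
\smallskip

(b) Fix $x\in G$ and put $p=\pi (x)$, $p_i=\pi (xg_i)$. Let $m$ be the median of $p,p_1,p_2$ in $\TT$, and $m'$ that of $p,p_3,p_4$. Their distances to $p$ are $(p_1|p_2)_p$ and $(p_3|p_4)_p$, so that
\begin{equation}\label{Medians}
j/\kappa -\kappa -2\eta\leqslant d_\TT (p,m),\ d_\TT (p,m')\leqslant R-3\eta\ .
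\end{equation}
On the other hand $(p_1|p_3)_p\leqslant\kappa +2\eta$. It follows that $p_1,m,m',p_3$ lie in this order on a geodesic, that $d_\TT (m,m')\geqslant 2L$, and that the segment $[m,m']$ leaves each of its endpoints in the direction of $p$.

For $z\in O_i$ we have $(\pi (xz)|p_i)_p\geqslant R-2\eta$. Compare this with (\ref{Medians}). We see that $\pi (xO_1)$ and $\pi (xO_2)$ lie in two distinct components of $\TT\setminus\{m\}$, neither of which contains $m'$. Likewise $\pi (xO_3)$ and $\pi (xO_4)$ lie in two distinct components of $\TT\setminus\{m'\}$, neither of which contains $m$.

The projection of the root on $[m,m']$ is at distance at least $L$ from one of the endpoints. We let $v(x)$ be such an endpoint. The first $L$ edges of the path from $v(x)$ to the root then lie in $[m,m']$. So the two components just found at $v(x)$ avoid the root, and they are the sets of descendants of two distinct children of $v(x)$.
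\smallskip

(c) The first assertion is contained in (\ref{Medians}). For the second, fix a geodesic $\gamma (0),...,\gamma (\ell )$ of $Y$ from $g_1$ to $g_3$. The vertex $v(x)$ and its $L$-th ancestor lie on $[m,m']\subset [p_1,p_3]$. Let $t(x)$ and $t'(x)$ be their distances to $p_1$. These integers differ by $L$. They belong to $[0,\ell ]$, because $d_\TT (p_1,p_3)\leqslant\ell +\eta$ and $d_\TT (m',p_3)\geqslant 2\eta$.

For $t\in\{t(x),t'(x)\}$, the vertex $\pi (x\gamma (t))$ is within $3\eta /2$ of $[p_1,p_3]$, and its projection on this segment is at a distance from $p_1$ which differs from $t$ by at most $3\eta /2$. Hence $\pi (x\gamma (t(x)))$ is within $3\eta$ of $v(x)$, and $\pi (x\gamma (t'(x)))$ is within $3\eta$ of the $L$-th ancestor of $v(x)$.

Now suppose that $v(x)=v(y)$, $t(x)=t(y)=t$ and $t'(x)=t'(y)=t'$. Then $x^{-1}y$ moves both $\gamma (t)$ and $\gamma (t')$ by at most $7\eta$, and these two points are at distance $L$. For a given $x$ this leaves at most $N$ possibilities for $y$. So a fibre of $v$ has at most $2(\ell +1)N$ elements.

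\begin{theorem}\label{AH} Let $d$ be a left invariant metric on $G$ which is bi-Lipschitz equivalent to a word metric and is divergent. Let $\omega$ be its growth rate. Then $K_{\omega ,1}$ is of weak type $(1,1)$.

The Cayley graph of $G$ relative to any finite generating set is admissible of type $(\omega ,1)$, and its operators $M$ and $\Ms$ are of weak type $(1,1)$.
\end{theorem}

\noi {\it Proof}. We have $\omega>1$ since $G$ contains a non-abelian free group. The measures of Lemma \ref{Density} satisfy
$$
\nu_1(u^{-1}O_i)=\nu_u(O_i)\leqslant\omega^{d(1,u)}\nu_1(O_i)\ ,\ u\in G\ .
$$
By Proposition \ref{Branch}(a) it follows that $\nu_1(O_i)>0$. Therefore $\nu_x(xO_i)=\nu_1(O_i)\geqslant c$ for all $x$ and $i$, and Proposition \ref{Branch}(b) gives condition (b) of Lemma \ref{Tree}. As $G$ is finitely generated, $d_Y\leqslant Cd$. Since also $d(x,y)\geqslant c$ for $x\neq y$, Proposition \ref{Branch}(c) gives condition (a) of that lemma. We conclude by Lemma \ref{Tree}, Theorem \ref{RankOne} and, for Cayley graphs, (\ref{Fekete}) and (\ref{DomSphere}).

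\begin{theorem}\label{Manifold} Let $V$ be the universal cover of a closed connected Riemannian manifold with fundamental group $G$. The centred maximal operator of $V$ is of weak type $(1,1)$ for the Riemannian volume.
\end{theorem}

\noi {\it Proof}. Fix $o\in V$ and a measurable fundamental domain $F$ contained in a ball $B_V(o,D)$. The metric $d(g,h)=d_V(go,ho)$ on $G$ is bi-Lipschitz equivalent to a word metric. Let $\beta (n)$ be the cardinal of a $d$-ball of radius $n+2D$. If $d(1,g)\leqslant n+n'+2D$, a geodesic from $o$ to $go$ contains a point within $n+D$ of $o$ and within $n'+D$ of $go$. This point is within $D$ of the orbit $Go$. Hence $\beta (n+n')\leqslant\beta (n)\beta (n')$, so $\beta (n)\geqslant\omega^n$. It follows that $d$ is divergent and that ${\rm vol}\,B_V(x,n)\geqslant c\,\omega^n$ for all real $n\geqslant 1$.

For $f\in L^1(V)$ put $\varphi (g)=\int_{gF}|f|$. A ball of radius $n\geqslant 1$ centred in $gF$ meets $hF$ only if $d(g,h)\leqslant n+2D$. So the average of $|f|$ over this ball is at most $C\,K_{\omega ,1}\varphi (g)$, and Theorem \ref{AH} controls the radii $n\geqslant 1$. The radii $n\leqslant 1$ are controlled by Vitali's argument, the volume being uniformly doubling at bounded scales.

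\section{Buildings}

In this section $X$ is the chamber graph of a thick regular locally finite building whose type $(W,S)$ is irreducible and infinite. Its growth rate $\omega$ is at least $2$. We use the measures $\nu_x$ of Lemma \ref{Density}. By (i) of {\S}2, for $B\subset W$ the number
$$
m(B)=\nu_x(\{z\ ;\ \delta (x,z)\in B\})=\lim_k\ \frac{1}{P_X(t_k)}\sum_{w\in B}q_wt_k^{l(w)}
$$
does not depend on $x$. Thus $m$ is a measure of mass $1$ on $W$, vanishing on finite sets. Left multiplication by $s\in S$ multiplies $q_wt^{l(w)}$ by $(q_st)^{\pm 1}$, so
\begin{equation}\label{Translate}
m(gB)\leqslant C^{l(g)}m(B)\ ,\ g\in W\ .
\end{equation}

We first suppose that $W$ is not affine. Then $W$ is not virtually cyclic, and by Ciobanu and Genevois \cite{CG} it has a contracting element for its action on its Cayley graph relative to $S$. Yang's extension lemma \cite{Ya} therefore applies, and reads as follows.

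\begin{lemma}\label{Extension} (Yang) There are a finite set $F\subset W$ and a constant $\epsilon$ with the following property. For all $w,g\in W$ there is $f\in F$ such that every geodesic from $1$ to $wfg$ passes within $\epsilon$ of $w$.
\end{lemma}

\begin{proposition}\label{NonAffine} If $W$ is not affine, then $X$ is admissible of type $(\omega ,1)$.
\end{proposition}

\noi {\it Proof}. For each $w\neq 1$ choose $s\in S$ with $l(ws)<l(w)$, and declare $ws$ to be the parent of $w$. This makes $W$ a rooted tree whose paths to the root are geodesics. Let $W_w$ be the set of descendants of $w$. If $\rho (x)=w\neq 1$, declare the parent of $x$ to be the unique chamber $s$-adjacent to $x$ with image $ws$ under $\rho$. This makes $X$ a tree $\TT$ rooted at $o$, in which $x$ has depth $d(o,x)$. By (ii) of {\S}2, $\TT_x=\{z\ ;\ \delta (x,z)\in w^{-1}W_w\}$. Hence
\begin{equation}\label{Cone}
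\nu_x(\TT_x)=m(w^{-1}W_w)\ ,\ w=\rho (x)\ .
\end{equation}

Fix $x$, put $w=\rho (x)$, and let $B$ be the union of the sets $w^{-1}W_{w'}$ for $w'$ within $\epsilon$ of $w$. Lemma \ref{Extension}, applied to the paths of our tree, shows that $W=\bigcup_{f\in F}f^{-1}B$. By (\ref{Translate}) we get $m(B)\geqslant c$. Up to a finite set, $B$ is the union of the boundedly many sets $w^{-1}W_{w''}$, where $w''=w's$ is a child of one of these $w'$. By (\ref{Translate}) again, one such $w''$ satisfies $m(w''^{-1}W_{w''})\geqslant c$.

In an apartment containing $o$ and $x$, let $v(x)$ be the chamber with $\rho (v(x))=w'$. Then $d(x,v(x))\leqslant\epsilon$, so $v$ satisfies condition (a) of Lemma \ref{Tree}. The chamber $v(x)$ has $q_s\geqslant 2$ children $y$ with $\rho (y)=w''$. For each of them (\ref{Cone}) gives $\nu_x(\TT_y)\geqslant\omega^{-\epsilon -1}\nu_y(\TT_y)\geqslant c$. So Lemma \ref{Tree} applies, with $\pi$ the identity.
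\medskip

We now suppose that $W$ is affine. We realize it as the affine Weyl group of a reduced root system in a Euclidean space of dimension $N$. The walls are the hyperplanes $\alpha =k$, where $\alpha$ is a root and $k\in\ZZ$, and the origin is a vertex of the base alcove $\afr$.

Choose non-zero translations $\tau_1,...,\tau_N\in W$ along the edges of one Weyl chamber, and transport them to the other Weyl chambers by the finite Weyl group. In each Weyl chamber these vectors span a parallelepiped bounded by walls, whose translates by $\tau_1^{k_1}\cdots\tau_N^{k_N}$, $k\in\NN^N$, tile the chamber. Let $W_0$ be the finite set of those $u\in W$ such that $u\afr$ lies in one of these parallelepipeds. For $u\in W_0$, using the translations of the Weyl chamber containing $u\afr$, we set
$$
g_{u,i}=u^{-1}\tau_iu\ ,\qquad g_u^k=g_{u,1}^{k_1}\cdots g_{u,N}^{k_N}\ .
$$

\begin{lemma}\label{Coordinates} Every element of $W$ is uniquely of the form $ug_u^k$, with $u\in W_0$ and $k\in\NN^N$. The numbers $l_i=l(g_{u,i})$ and $a_i=q_{g_{u,i}}$ do not depend on $u$, and $l(ug_u^k)=l(u)+\sum_ik_il_i$. Consequently
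\begin{equation}\label{Poincare}
P_X(t)=\Big(\sum_{u\in W_0}q_ut^{l(u)}\Big)\prod_{i=1}^N\frac{1}{1-a_it^{l_i}}\ .
\end{equation}
\end{lemma}

\noi {\it Proof}. The first assertion expresses the tiling. Let $\alpha$ be a root which is positive on the Weyl chamber containing $u\afr$. The integer part of $\alpha$ is $0$ or $-1$ on $\afr$, it is non-negative on $u\afr$, and it does not decrease under any $\tau_i$. So no wall is crossed twice when one goes from $\afr$ to $u\afr$ and then applies the $\tau_i$ successively. Hence $l(ug_u^k)=l(u)+\sum_ik_i\,l(g_{u,i})$.

For fixed $i$, the elements $g_{u,i}$ are conjugate in $W$. The values of $l$, and of $\log q_w$, on their $n$-th powers thus differ by a bounded amount. These values are linear in $n$, so they are equal. Formula (\ref{Poincare}) follows.
\medskip

By (\ref{Poincare}), $\omega$ is the largest of the numbers $a_i^{1/l_i}$. We choose the numbering so that this maximum is attained exactly for $i=1,...,r$.

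\begin{proposition}\label{Affine} If $W$ is affine, then $X$ is admissible of type $(\omega ,r)$.
\end{proposition}

\noi {\it Proof}. Let $\Lambda =\NN^r\times\{0\}\subset\NN^N$. For a chamber $x$ with $\rho (x)=ug_u^k$ we set
$$
\chi (x)=(u,k_2,...,k_r),\quad h(x)=k_1,\quad U(x)=\{z\in X\ ;\ \delta (x,z)=g_u^j\ \text{for some } j\in\Lambda\}\ .
$$
Since $a_1\geqslant 2$, there are distinct chambers $x_0$, $x_1$ with $\delta (x,x_i)=g_{u,1}$. They have colour $\chi (x)$ and height $h(x)+1$. We put $U_i(x)=U(x_i)\subset U(x)$.

If $z\in U(x)$, then $\rho (z)=ug_u^{k+j}$ with $j\in\Lambda$, so $z$ determines $k_{r+1},...,k_N$. Therefore $z$, $\chi (x)$ and $h(x)$ determine $\rho (x)$, and then $x$ by (ii) of {\S}2. So the sets $U(x)$ of a given colour and height are pairwise disjoint. This gives (B4), and $U_0(x)\cap U_1(x)=\emptyset$. If $\chi (y)=\chi (x)$ and $h(y)>h(x)$, then by (ii) there is a chamber $y'$ of the same colour and of height $h(x)+1$ with $U(y)\subset U(y')$. This gives (B3).

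By (\ref{Poincare}), the quotient $P_X(t)^{-1}\prod_{i\leqslant r}(1-a_it^{l_i})^{-1}$ has a positive limit at $1/\omega$, and this limit is $\nu_x(U(x))$ for every $x$. As $d(x,x_i)=l_1$, (B2) follows from (B1). If $\rho (x)=ug_u^k$ and $\rho (y)=ug_u^{k'}$, then $d(x,y)\geqslant l(g_u^{k'-k})\geqslant c\,\max_i|k_i-k'_i|$. This gives (B5).
\smallskip

We turn to the size of the spheres. If $n$ is a multiple of $l_1\cdots l_r$, there are at least $c\,(1+n)^{r-1}$ elements $g_u^j$, $j\in\Lambda$, of length $n$, and each of them has $q_w=\omega^n$. So $\sigma_n\geqslant c\,(1+n)^{r-1}\omega^n$ for these $n$, and then for all $n$ because $\sigma_{n+1}\leqslant\sigma_1\sigma_n$.
\smallskip

It remains to prove (\ref{Gap}). We first show that $X$ is non-amenable. Fix $n$. Since $W$ is infinite, for each chamber $x$ we may choose $w_x$ of length $n$ with $l(\rho (x)w_x)=l(\rho (x))+n$. Link $x$ to the chambers $z$ with $\delta (x,z)=w_x$; there are at least $2^n$ of them. By (ii), $x$ is determined by $z$ and $w_x$. So each $z$ is linked from at most $C(1+n)^N$ chambers. For $n$ large, the $n$-neighbourhood of any finite set $E$ therefore has at least $2|E|$ elements.

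Let $e_s$ be the orthogonal projection of $\ell^2(X)$ given by averaging over $s$-panels. By non-amenability and the Cheeger inequality \cite{Do},
\begin{equation}\label{Cheeger}
\sum_{s\in S}\Vert f-e_sf\Vert_2^2\geqslant c\,\Vert f\Vert_2^2\ .
\end{equation}
The operator $P_s=q_s^{-1}T_s$ equals $e_s-q_s^{-1}(1-e_s)$. Hence
$$
\Vert f\Vert_2^2-\Vert P_sf\Vert_2^2\geqslant\tfrac34\Vert f-e_sf\Vert_2^2\ ,\qquad \Vert f-P_sf\Vert_2\leqslant\tfrac32\Vert f-e_sf\Vert_2\ .
$$
Suppose that a product of operators $P_s$ involving every $s\in S$ had norm $1$. Applying these two inequalities to its factors in turn, we would find unit vectors $f$ with all the $\Vert f-e_sf\Vert_2$ arbitrarily small, contrary to (\ref{Cheeger}). So such a product has norm less than $1$.

The proper standard parabolic subgroups of $W$ are finite. So there is $n_0$ such that each of the finitely many reduced words of length $n_0$ involves every $s\in S$. Cutting a reduced expression of $w$ into blocks of length $n_0$, we get $\Vert T_w\Vert\leqslant C\zeta^{l(w)}q_w$ with $\zeta<1$. Thus $\Vert A_n\Vert\leqslant C\zeta^n\sigma_n$, which implies (\ref{Gap}).

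\section{A weak type criterion with application to Coxeter groups, Artin groups and buildings}

We now allow an arbitrary number of colours.

\begin{theorem}\label{Criterion} Let $X$ be a homogeneous graph which has a branching system of type $(\omega ,r)$ and satisfies (\ref{Gap}). Then $K_{\omega ,r}$ is of weak type $(1,1)$.
\end{theorem}

\noi {\it Proof}. Let $f\geqslant 0$ have finite support. By homogeneity in $f$ it suffices to prove that $|\{K_{\omega ,r}f>2\}|\leqslant C\Vert f\Vert_1$. Put $D=\sigma_1+1$, so that $|B(y,n)|\leqslant D^n$, and put $\epsilon =\log (\omega /\theta )>0$. Writing $n=d(x,y)$, we decompose $K_{\omega ,r}f(x)=F_1(x)+F_2(x)+F_3(x)$ as follows: $F_1$ collects the terms with $f(y)\geqslant D^n$, $F_2$ the other terms with $f(y)\leqslant e^{\epsilon n}$, and $F_3$ the terms with $e^{\epsilon n}<f(y)<D^n$.
\smallskip

For a given $y$, at most $f(y)$ points $x$ satisfy $D^{d(x,y)}\leqslant f(y)$. So the support of $F_1$ has at most $\Vert f\Vert_1$ elements.
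\smallskip

Let $f_n=f\,1_{\{f\leqslant e^{\epsilon n}\}}$. Then $F_2\leqslant\sum_n\omega^{-n}A_nf_n$ and $\Vert f_n\Vert_2^2\leqslant e^{\epsilon n}\Vert f\Vert_1$. By (\ref{Gap}),
$$
\Vert F_2\Vert_2\leqslant C\sum_{n\geqslant 0}e^{-\epsilon n}e^{\epsilon n/2}\Vert f\Vert_1^{1/2}\leqslant C\Vert f\Vert_1^{1/2}\ .
$$
Hence $|\{F_2>1\}|\leqslant C\Vert f\Vert_1$.
\smallskip

In a term of $F_3$ the number $R_y=\log f(y)$ is positive, and $R_y/\log D<n<R_y/\epsilon$. For each colour $\chi$, let $Y_\chi$ be the set of those $y$ with $f(y)>1$ such that $B(y,R_y/\epsilon )$ contains a point of colour $\chi$, and set
$$
\mu_\chi =\sum_{y\in Y_\chi}(1+R_y)^{1-r}f(y)\,\nu_y\ .
$$
By (B5), a point $y$ belongs to at most $C(1+R_y)^{r-1}$ of the sets $Y_\chi$. Therefore $\sum_\chi\mu_\chi (\Omega )\leqslant C\Vert f\Vert_1$. Every $y$ contributing to $F_3(x)$ lies in $Y_{\chi (x)}$ and satisfies $(1+n)^{1-r}\leqslant C(1+R_y)^{1-r}$. So (\ref{Kernel}) gives
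$$
F_3(x)\leqslant C\,\mu_{\chi (x)}(U_i(x))\ ,\ i=0,1\ .
$$
We apply Lemma \ref{Count} to each colour and add the results. This gives $|\{F_3>1\}|\leqslant C\Vert f\Vert_1$ and completes the proof.

\begin{corollary}\label{Products} Let $X$ be a finite product of homogeneous graphs, and let $\omega$ be the largest of their growth rates. Assume that $\omega>1$ and that each factor of growth rate $\omega$ is admissible. Then $M$ and $\Ms$ are of weak type $(1,1)$ on $X$.
\end{corollary}

\noi {\it Proof}. Write $X=X'\times Z$, where $X'$ is the product of the factors of growth rate $\omega$. By Proposition \ref{Product}, $X'$ is admissible of some type $(\omega ,r)$. The Poincar\'e series of a product is the product of the Poincar\'e series, so $P_Z(1/\omega )<\infty$. For $f\geqslant 0$ on $X$ and $z\in Z$, put
$$
f_z(x')=\sum_{z'\in Z}\omega^{-d(z,z')}f(x',z')\ .
$$
Then $\sum_z\Vert f_z\Vert_1=P_Z(1/\omega )\Vert f\Vert_1$ and $K_{\omega ,r}f(x',z)\leqslant K_{\omega ,r}f_z(x')$. We apply Theorem \ref{Criterion} to each $f_z$ on $X'$ and sum over $z$. This shows that $K_{\omega ,r}$ is of weak type $(1,1)$ on $X$. The spheres of $X$ are at least as large as those of $X'$, so we conclude by (\ref{DomSphere}).
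\medskip

We can now prove the result announced in the introduction.

\begin{theorem}\label{Main} The operator $M$ is of weak type $(1,1)$ on:

(a) every Coxeter group of finite rank, with its Coxeter generators;

(b) every finitely generated right-angled Artin group, with its standard generators;

(c) every braid group, with the simple braids as generators;

(d) the chamber graph of every thick regular locally finite building of finite rank.

\noi In cases (a), (b) and (d) the same is true of $\Ms$ whenever the growth is exponential.
\end{theorem}

\noi {\it Proof}. (a), (b) The Cayley graph is the product of those of the irreducible factors. An irreducible Coxeter group is finite, affine or acylindrically hyperbolic (\cite{CF} and \cite{Os} {\S}8; see also \cite{CG}). An irreducible right-angled Artin group is cyclic or acylindrically hyperbolic (\cite{Os} {\S}8). If some factor is acylindrically hyperbolic, then so are all the factors of maximal growth rate, and we apply Theorem \ref{AH} and Corollary \ref{Products}. Otherwise the group is virtually abelian, its counting measure is doubling, and the assertion on $M$ is classical.
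\smallskip

(d) There is nothing to prove if the building is finite. Otherwise we use (iv) of {\S}2, Propositions \ref{NonAffine} and \ref{Affine}, and Corollary \ref{Products}.
\smallskip

(c) We may assume that the braid group $G$ has at least three strands. Let $\Delta$ be the half twist. The simple braids are its non-trivial positive divisors, and the centre of $G$ is generated by $\Delta^2$. The quotient $\bar G=G/\langle\Delta^2\rangle$ is acylindrically hyperbolic \cite{CW}. We give it the image of our generating set, and let $\omega$ be its growth rate.

Pull back to $G$ the measures, heights and subsets of the one-coloured branching system of $\bar G$ constructed in {\S}4. Take as colour the exponent sum $\chi$ : $G\lra\ZZ$. The projection $G\lra\bar G$ is $1$-Lipschitz and is injective on each colour, and a ball of radius $n$ carries at most $C(1+n)$ colours. So we obtain a branching system of type $(\omega ,2)$ on $G$.

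For $f\in\ell^2(G)$, let $\bar f(\bar x)$ be the $\ell^2$ norm of $f$ on the fibre over $\bar x$. A ball of radius $n$ meets each fibre in at most $C(1+n)$ points. By the triangle inequality,
$$
\overline{A_nf}(\bar x)\leqslant\sum_{g\in S(1,n)}\bar f(\bar x\bar g)\leqslant C(1+n)\sum_{j\leqslant n}\bar A_j\bar f(\bar x)\ ,
$$
where the $\bar A_j$ are the sphere operators of $\bar G$. Hence $G$ inherits (\ref{Gap}) from $\bar G$, and $K_{\omega ,2}$ is of weak type $(1,1)$ on $G$ by Theorem \ref{Criterion}.

Finally, let $\inf g$ and $\sup g$ be the largest and the smallest integers such that $\Delta^{\inf g}\preceq g\preceq\Delta^{\sup g}$ for the prefix order. By \cite{Ch} the word length of $g$ is $\max (\sup g,0)-\min (\inf g,0)$. If $g$ has length at most $n$, then $\sup g-\inf g\leqslant n$, so $g\Delta^{2j}$ has length at most $n$ as soon as $-n\leqslant\inf g+2j\leqslant 0$. Thus each element of the ball of radius $n$ in $\bar G$ has at least $(1+n)/4$ lifts in the ball of radius $n$ in $G$. By (\ref{Fekete}) the latter ball has at least $(1+n)\omega^n/4$ elements, and (\ref{DomBall}) finishes the proof.

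\end{document}
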